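# Wavefront sets of $p$-adic classical groups via the twisted endoscopic character relation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the wavefront upper bound conjecture of Ciubotaru–Kim and Hazeltine–Liu–Lo–Shahidi for symplectic, special orthogonal, unitary and metaplectic groups over every $p$-adic field. We also prove Jiang's conjecture for local Arthur packets of quasi-split classical groups, including the assertion that the bound is attained. Descending the twisted endoscopic character relation to Lie algebras gives an inequality between dimensions of nilpotent orbits. Applying it along a tower of groups of growing rank turns it into an inequality for the closure order.

## 1. Introduction

Let $G$ be a connected reductive group over a $p$-adic field $F$. An irreducible representation $\pi$ of $G(F)$ gives rise to nilpotent orbits in two ways. First, near the identity its character is a linear combination of Fourier transforms of nilpotent orbital integrals. The maximal orbits which occur form the *wavefront set* of $\pi$. Second, the restriction of the $L$-parameter $\phi$ of $\pi$ to $\mathrm{SL}_2(\mathbb C)$ determines a nilpotent orbit $\mu^D(\phi)$ of the dual group. Likewise, the Arthur $\mathrm{SL}_2(\mathbb C)$ of an $A$-parameter $\psi$ determines an orbit $\mu^A(\psi)$.

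Shahidi's generic packet conjecture [Sha90] is the first instance of a relation between these invariants. The general relation is expected to involve the Barbasch–Vogan duality $d$ and the Aubert involution $\pi\mapsto\hat\pi$.

**Conjecture 1.1** ([CK24], [HLLS24]). *If $\pi$ has $L$-parameter $\phi$, then every orbit in the wavefront set of $\hat\pi$ lies in the closure of $d(\mu^D(\phi))$.*

**Conjecture 1.2** (Jiang; [Jia14], [LS25]). *Let $G$ be quasi-split and let $\Pi_\psi$ be an Arthur packet. Every orbit in the wavefront set of a member of $\Pi_\psi$ lies in the closure of $d(\mu^A(\psi))$. Moreover, the wavefront set of some member meets $d(\mu^A(\psi))$.*

Let us recall what is known. Wavefront sets of large classes of unipotent representations were computed in [Wal18] and [CMBO]. Ciubotaru–Kim [CK24] treated depth-zero supercuspidal representations of classical groups, and the group $G_2$. Hazeltine–Liu–Lo–Shahidi [HLLS24] reduced Conjecture 1.1 to discrete series $\pi$ and related the two conjectures. Liu–Shahidi [LS25] obtained partial results on Conjecture 1.2 by comparing dimensions of orbits under endoscopic transfer. The global upper bound is due to Jiang–Liu [JL].

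The closest work known to us is that of Atobe–Ciubotaru [AC26]. It treats both conjectures for split classical groups, for large $p$ and under an additional hypothesis. It rests on Waldspurger's computation of the transfer of nilpotent orbital integrals [Wal01], which requires $p$ to be large and the group to be unramified.

Our results have no condition on $p$ or on ramification.

**Theorem 1.3** (Theorems 6.2 and 8.1). *Conjecture 1.1 holds for all symplectic, special orthogonal and unitary groups over $F$, quasi-split or not. Its analogue for metaplectic groups also holds.*

**Theorem 1.4** (Theorem 7.2). *Conjecture 1.2 holds for all quasi-split symplectic, special orthogonal and unitary groups over $F$.*

For even special orthogonal groups, parameters and orbits are taken up to the outer automorphism, as in [Art13].

We now outline the proof. Our starting point is the method of Oi [Oi26]. He expresses both sides of the twisted endoscopic character relation through Fourier transforms of semisimple orbital integrals on descended Lie algebras. These Lie algebras are linked by Waldspurger's standard and non-standard endoscopy [Wal08], and the comparison involves rescaling the deep part of an element by $p^{2m}$.

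We use this descent in the opposite direction. The character relation is our input, and the orbits are nilpotent. Rescaling then detects their dimensions. For $G$ orthogonal or unitary, the outcome is
$$\sum_i(\lambda^t_i)^2\ \ge\ \sum_i\mu_i^2 .\tag{1.1}$$
Here $\pi$ is a discrete series representation, $\mu=\mu^D(\phi)$, and $\lambda$ is the partition of an orbit in the wavefront set of $\hat\pi$. Comparing degrees of homogeneity in this way goes back to [Sha90], [Kon02] and [Var17] for regular orbits, and is also the approach of [LS25].

The inequality (1.1) is much weaker than the conjecture, which concerns all partial sums of $\lambda^t$ and $\mu$. The new step is an amplification. By Mœglin's description of discrete series, we can add $2m$ to each of the $k$ largest parts of $\mu$ and obtain a representation of a larger group. Its Jacquet modules show that the wavefront set of its dual gains at least $2m$ rows of length $k$. In (1.1) for this representation, the terms in $m^2$ cancel. The terms linear in $m$ give exactly the desired inequality for the $k$-th partial sums. Thus we never need to compute the transfer of a nilpotent orbital integral.

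To see that the bound is attained, we prove two non-vanishing results. One concerns the leading coefficient of a twisted character, and the other concerns the transfer of leading terms.

We use the endoscopic classification [Art13], [Mok15]. The results which it assumed are now supplied by [AGIKMS] and [HD26]. We do not treat exceptional groups, nor the question whether the bound of Conjecture 1.1 is attained in every non-tempered $L$-packet.

**Organization of this paper.** Section 2 fixes notation. Section 3 deals with local character expansions, ordinary and twisted. Section 4 lists the facts that we need from the endoscopic classification. Section 5 carries out the descent, and Section 6 the amplification. Arthur packets are treated in Section 7 and metaplectic groups in Section 8.

## 2. Notation and conventions

### 2.1. Fields and groups

Let $F$ be a finite extension of $\mathbb Q_p$, with ring of integers $\mathfrak o$, uniformizer $\varpi$ and residue field of order $q$. We fix an additive character $\psi_F$ of conductor $\mathfrak o$. We often identify groups and Lie algebras with their $F$-points.

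A *classical group* is $G=\mathrm{Sp}(V)$, $\mathrm{SO}(V)$ or $\mathrm U(V)$. Here $V$ is a non-degenerate space over $E$, where $E=F$ in the first two cases and $E/F$ is quadratic in the third. Let $N$ be the dimension of the standard representation of $\hat G$. We put
$$\epsilon=1\ \text{ if $G$ is symplectic},\qquad \epsilon=0\ \text{ otherwise.}$$
If $G$ is even orthogonal, representations and parameters are taken up to the outer automorphism, and virtual characters are averaged over it.

### 2.2. Partitions

Partitions are padded with zeros when necessary. We put
$$|c|_k=c_1+\dots+c_k,\qquad \|c\|^2=\sum_i c_i^2,\qquad \operatorname{alt}(c)=c_1-c_2+c_3-\cdots .$$
The function $k\mapsto|c|_k$ is concave, and $0\le\operatorname{alt}(c)\le c_1$. A *corner* of $c$ is an index $k$ with $c_k>c_{k+1}$. We write $\le$ for the dominance order, $c^t$ for the transpose, $\cup$ for the union and $+$ for the termwise sum.

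Moving one box to an earlier row increases $\|c\|^2$ by at least $2$ and changes $c_1$ by at most $1$. Hence
$$\|c\|^2\ \text{ and }\ \|c\|^2\pm c_1\ \text{ are increasing for the dominance order.}\tag{2.1}$$

The *type* of a nilpotent orbit $O$ is its Jordan type on $V$. We put $z(O)=\dim G-\dim O$. If $O$ has type $\lambda$ and $c=\lambda^t$, then by [CM93, §6.1]
$$z=\|c\|^2\ \ (\text{unitary}),\qquad 2z=\|c\|^2+\operatorname{alt}(c)\ \ (\text{symplectic}),\qquad 2z=\|c\|^2-\operatorname{alt}(c)\ \ (\text{orthogonal}).\tag{2.2}$$
A partition $\lambda$ of $M$ is orthogonal if and only if $|\lambda^t|_k\equiv M \pmod 2$ for all odd $k$. It is symplectic if and only if $|\lambda^t|_k$ is even for all even $k$.

### 2.3. Barbasch–Vogan duality

Let $\mu$ be the partition of $N$ attached to a nilpotent orbit of $\hat G$. Its dual [BV85] is
$$d(\mu)=\mu^t,\qquad ((\mu^t)^+)_B,\qquad ((\mu^t)^-)_C,\qquad (\mu^t)_D$$
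for $G$ unitary, odd orthogonal, symplectic and even orthogonal, respectively. The superscript $+$ adds $1$ to the largest part, and $-$ subtracts $1$ from the smallest part. The subscript denotes the collapse, that is, the largest partition of the indicated kind below the given one.

**Lemma 2.1.** *For the type $\lambda$ of a nilpotent orbit of $G$, the following are equivalent:*

1. *$\lambda\le d(\mu)$;*
2. *$|\lambda^t|_k\ge|\mu|_k-\epsilon$ for all $k$;*
3. *$|\lambda^t|_k\ge|\mu|_k-\epsilon$ for all corners $k$ of $\mu$.*

*Proof.* The function $|\mu|_k$ is piecewise linear, with breaks only at the corners. So (2) and (3) are equivalent by concavity.

In (1) we may omit the collapse. After transposing, (1) reads $\lambda^t\ge\mu$ in the unitary and even orthogonal cases, and $\lambda^t\ge\mu\cup(1)$ in the odd orthogonal case. These conditions are equivalent to (2).

In the symplectic case, let $k_1$ be the first corner. Then (1) says that $|\lambda^t|_k\ge|\mu|_k$ for $k<k_1$ and $|\lambda^t|_k\ge|\mu|_k-1$ for $k\ge k_1$. If (2) holds, concavity on $[0,k_1]$ gives $|\lambda^t|_k>|\mu|_k-1$ for $k<k_1$. So (1) and (2) are again equivalent. ∎

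Suppose that $G$ is not unitary. We call $\mu$ *pure* if all its parts are even, for $G$ odd orthogonal, or all its parts are odd, for $G$ symplectic or even orthogonal. In general $\mu=\mu'\cup\kappa\cup\kappa$, where $\mu'$ is pure and the parts of $\kappa$ have the other parity.

**Lemma 2.2.** *We have $2z(d(\mu))=\|\mu'\|^2+(-1)^\epsilon\operatorname{alt}(\mu')+2\|\kappa\|^2$.*

*Proof.* The orbit $d(\mu)$ is induced from the orbit $\kappa^t\times d(\mu')$ of a Levi subgroup [BV85, Proposition A2], and induction preserves $z$. So we may assume that $\mu=(\mu_1,\dots,\mu_\ell)$ is pure. In the odd orthogonal case we make $\ell$ odd by allowing $\mu_\ell=0$. Then $c=d(\mu)^t$ is
$$\begin{array}{ll}
(\mu_1+1,[\mu_2-1,\mu_3+1],\dots,[\mu_{\ell-1}-1,\mu_\ell+1])&\text{(odd orthogonal)},\\
(\mu_1+1,[\mu_2-1,\mu_3+1],\dots,\mu_\ell-1)&\text{(even orthogonal)},\\
([\mu_1-1,\mu_2+1],[\mu_3-1,\mu_4+1],\dots,\mu_\ell-1)&\text{(symplectic)},
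\end{array}$$
where a bracket is replaced by $\mu_i,\mu_{i+1}$ if $\mu_i=\mu_{i+1}$. Indeed, these partitions have the smallest partial sums allowed by Lemma 2.1 (2), the parity conditions of §2.2 and concavity.

In the orthogonal cases, (2.2) gives
$$2z=\sum_i c_i(c_i+(-1)^i)=\sum_i\mu_i(\mu_i-(-1)^i).$$
In the symplectic case the same computation holds with both signs reversed. ∎

## 3. Local character expansions

### 3.1. Wavefront sets

We identify $\mathfrak g$ with its dual by an invariant form $\langle\ ,\ \rangle$. For a nilpotent $G(F)$-orbit $O\ni e$, let $\beta_O$ be the invariant measure which on the tangent space $\mathfrak g/\mathfrak g_e$ is self-dual for $\psi_F(\langle e,[X,Y]\rangle)$. Let $\hat\beta_O$ be the function representing the distribution $\int_O\psi_F(\langle\xi,\cdot\rangle)\,d\beta_O(\xi)$. By [HC99], any virtual character has an expansion
$$\Theta(\exp X)=\sum_O c_O\,\hat\beta_O(X)$$
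near $0$. We say that $O$ *occurs* in $\Theta$ if $c_O\ne0$.

We use the following results of Mœglin–Waldspurger [MW87, I.16, I.17, II.1.3, II.2]. Varma [Var14] removed their assumption $p\neq2$.

* **(W1)** For irreducible $\pi$, the maximal orbits occurring in $\pi$ are the maximal orbits for which $\pi$ has a non-zero degenerate Whittaker model. Their coefficients are positive. Hence an orbit occurring in a constituent of a finite length representation lies in the closure of an orbit occurring in the whole representation.
* **(W2)** An orbit occurring in $\operatorname{Ind}_P^G\sigma$ lies in the closure of $G\cdot(O+\mathfrak n_P)$ for some $O$ occurring in $\sigma$.
* **(W3)** Let $\Pi$ be an irreducible representation of a general linear group, whose Zelevinsky segments have lengths $b_i$ and are built from supercuspidal representations of $\mathrm{GL}_{n_i}$. Let $\kappa$ be the partition in which $b_i$ is repeated $n_i$ times. Then the orbit of type $\kappa^t$ is the unique maximal orbit occurring in $\Pi$, and its coefficient is $1$.

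**Lemma 3.1.** *Let $\pi$ be irreducible and let $\sigma$ be a constituent of a Jacquet module $r_P(\pi)$. Then every orbit occurring in $\sigma$ lies in the closure of an orbit occurring in $\pi$.*

*Proof.* We may assume that the orbit is maximal. By (W1), $\sigma$ has a non-zero degenerate Whittaker model for a pair $(e,\varphi)$, with $e$ in this orbit and $\varphi$ a cocharacter of the Levi subgroup. By exactness, so does $r_P(\pi)$. Let $\zeta$ be a central cocharacter of the Levi subgroup which defines $P$. For large $j$, the model of $\pi$ for $(e,\varphi+j\zeta)$ is the model of $r_P(\pi)$ for $(e,\varphi)$. Now apply (W1) to $\pi$. ∎

A virtual character of a classical group is called *$\mu$-bounded* if the types of all orbits occurring in it satisfy Lemma 2.1 (2). This condition becomes stronger as $\mu$ increases.

**Lemma 3.2.** *Let $\pi_0$ be a $\mu$-bounded representation. Let $\sigma$ be a representation of a general linear group over $E$ in which only orbits of type $\le\kappa^t$ occur. Then every constituent of $\sigma\rtimes\pi_0$ is $(\mu\cup\kappa\cup\kappa)$-bounded.*

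*Proof.* Induction of orbits in $\mathrm{GL}(V)$ is the termwise sum of partitions. By (W1) and (W2), any type $\lambda$ in question therefore satisfies $\lambda^t\ge\lambda_0^t\cup\kappa\cup\kappa$ for a type $\lambda_0$ occurring in $\pi_0$. Now use $|a\cup b|_k=\max_{i+j=k}(|a|_i+|b|_j)$. ∎

### 3.2. The order of a character

We define $\operatorname{ord}\Theta$ to be the minimum of $z(O)$ over the orbits occurring in $\Theta$. Let $r$ be the rank of $G$ and $D$ the Weyl discriminant. We put $\Phi_\Theta=|D|^{1/2}\Theta$ and $\hat\iota_O=|D|^{1/2}\hat\beta_O$. For regular semisimple $X$ and large $m$, homogeneity gives
$$\Phi_\Theta(\exp\varpi^{2m}X)=\sum_Oc_O\,q^{-m(z(O)-r)}\,\hat\iota_O(X).\tag{3.1}$$
The functions $\hat\iota_O$ are linearly independent, locally constant on the regular semisimple set, and locally bounded on $\mathfrak g$ [HC99]. Therefore
$$\operatorname{ord}\Theta\ge a\iff q^{m(a-r)}\,\Phi_\Theta(\exp\varpi^{2m}X)\text{ is bounded as }m\to\infty\text{ for each }X.\tag{3.2}$$
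It suffices to test $X$ in a dense subset. The *leading term* of $\Theta$ is the sum of the $c_O\hat\iota_O$ with $z(O)=\operatorname{ord}\Theta$.

### 3.3. Twisted characters of general linear groups

Let $L=\mathrm{GL}_N(E)$, regarded as a group over $F$, with the form $\operatorname{Tr}_{E/F}\operatorname{tr}(XY)$ on $\mathfrak l$. Let $\theta$ be the involution defined by a non-degenerate symmetric, alternating or hermitian form. Write $\mathfrak l=\mathfrak l^+\oplus\mathfrak l^-$ for its eigenspace decomposition, and $L_\theta$ for the connected group of fixed points.

Let $\Pi$ be an irreducible representation of $L$ with an invertible operator $A$ such that $A\Pi(x)A^{-1}=\Pi(\theta x)$. By [Clo87], the twisted character $\Theta_{\tilde\Pi}$ is locally integrable, and
$$\Theta_{\tilde\Pi}(\exp(X)\theta)=\sum_{O\subset\mathfrak l^+}c^\theta_O\,\hat\beta_O(X)$$
for $X\in\mathfrak l^+$ near $0$. We define $\operatorname{ord}\tilde\Pi$ from this expansion, with $z$ computed in $L_\theta$. The twisted discriminant of $\exp(X)\theta$ is a constant multiple of $|D(X)|$ near $0$, so (3.2) remains valid.

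The next proposition is a variant of results of [Kon02] and [Var17]. We give a proof, in the manner of [MW87], which covers all orbits and all $p$.

**Proposition 3.3.** *Let $\nu$ be the type of the maximal orbit occurring in $\Pi$, and let $O\subset\mathfrak l^+$ be a nilpotent orbit.*

1. *If $c^\theta_O\neq0$, then $O$ has type $\le\nu$.*
2. *If $O$ has type $\nu$, then $c_O^\theta\ne0$.*

*Proof.* Let $e\in\mathfrak l^+$ be nilpotent. Let $\Lambda=\Lambda^+\oplus\Lambda^-$ be a lattice in $\mathfrak l$ with $\langle e,[\Lambda,\Lambda]\rangle\subset2\mathfrak o$. For large $n$, the Campbell–Hausdorff formula shows that $K_n=\exp(\varpi^n\Lambda)$ is a group, and that
$$\chi_n(\exp X)=\psi_F(\varpi^{-2n}\langle e,X\rangle)$$
is a $\theta$-invariant character of it. Let $W_n$ be the $\chi_n$-isotypic subspace of $\Pi$. Averaging $\bar\chi_n\Theta_\Pi$ over $K_n$ gives
$$\dim W_n=\sum_{O'\subset\mathfrak l}c_{O'}\,q^{n\dim O'}\beta_{O'}(e+\varpi^n\Lambda^\perp).\tag{3.3}$$

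For large $n$, the map $(X,Y)\mapsto x=\exp(Y/2)\exp(X)\exp(Y/2)$ is a bijection $\varpi^n\Lambda^+\times\varpi^n\Lambda^-\to K_n$ preserving normalized Haar measures. The element $x\theta$ is conjugate to $\exp(X)\theta$ by $\exp(Y/2)$. Since $\log x$ equals $X+Y$ up to terms of degree at least three, and $e\perp\mathfrak l^-$, we have $\chi_n(x)=\chi_n(\exp X)$. Averaging $\bar\chi_n(x)\Theta_{\tilde\Pi}(x\theta)$ therefore gives
$$\operatorname{tr}(A\mid W_n)=\sum_{O'\subset\mathfrak l^+}c^\theta_{O'}\,q^{n\dim O'}\beta_{O'}\bigl(e+\varpi^n(\Lambda^\perp\cap\mathfrak l^+)\bigr).\tag{3.4}$$
For large $n$, only orbits whose closure contains $e$ contribute to (3.3) and (3.4).

(1) Suppose that $O$ is a counterexample of maximal dimension, and take $e\in O$. Then $W_n=0$ by (3.3). But (3.4) has exactly one non-zero term, namely that of $O$. This is a contradiction.

(2) Take $e\in O$. By (1), only $O$ can contribute to (3.4). So it suffices to find $\Lambda$ with $\operatorname{tr}(A\mid W_n)\ne0$ for large $n$.

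Choose a $\theta$-stable complement of the centralizer $\mathfrak l_e$. The form $\langle e,[X,Y]\rangle$ is symplectic on it, and the two eigenspaces of $\theta$ are orthogonal. Choose a self-dual lattice $\Lambda_1$ in the complement and a lattice $\Lambda_0$ in $\mathfrak l_e$, both compatible with the eigenspace decompositions. Put
$$\Lambda=\Lambda_0\oplus2\Lambda_1,\qquad\Lambda'=\Lambda_0\oplus\tfrac12\Lambda_1,\qquad K_n'=\exp(\varpi^n\Lambda'),\qquad h=[\Lambda_1:2\Lambda_1].$$

Only the $L$-orbit of $e$ contributes to (3.3), and its coefficient is $1$ by (W3). For large $n$ the volume in (3.3) can be computed on the tangent space $\mathfrak l/\mathfrak l_e$, where it is the volume of $\frac12\varpi^n\Lambda_1$. Thus $\dim W_n=h$.

The group $K'_n$ normalizes $(K_n,\chi_n)$, and $K_n'/K_n\cong\frac12\Lambda_1/2\Lambda_1$. The commutator pairing on this quotient is $\psi_F(\langle e,[X,Y]\rangle)$, which is perfect. By the Stone–von Neumann theorem, $K_n'$ has a unique irreducible representation $\tau$ above $\chi_n$. It has dimension $h$, and its character vanishes outside $K_n$. Hence $W_n\cong\tau$.

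By Schur's lemma, the average of $\tau(x)^{-1}A\tau(x)$ over $K_n'$ is $h^{-1}\operatorname{tr}(A\mid W_n)$. Multiplying by $A^{-1}$ and taking traces, we get
$$h^{-1}\operatorname{tr}(A\mid W_n)\operatorname{tr}(A^{-1}\mid W_n)=\frac1{\operatorname{vol}K'_n}\int_{K_n'}\operatorname{tr}\tau(x^{-1}\theta(x))\,dx .$$
Write $x=\exp(X)\exp(Y)$ with $X\in\mathfrak l^+$ and $Y\in\mathfrak l^-$. Then $x^{-1}\theta(x)=\exp(-2Y)$. The integrand is $0$ if this element is outside $K_n$. Otherwise it is $h$, because $e\perp Y$. So the integral is positive. ∎

## 4. Review of the endoscopic classification

### 4.1. Parameters

We regard $L$-parameters and $A$-parameters of $G$ as $N$-dimensional conjugate self-dual representations of $W_E\times\mathrm{SL}_2$ and $W_E\times\mathrm{SL}_2\times\mathrm{SL}_2$, respectively. Let $S_a$ be the irreducible representation of $\mathrm{SL}_2$ of dimension $a$. The partitions $\mu^D$ and $\mu^A$ record the restrictions to the first and second $\mathrm{SL}_2$.

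A bounded $L$-parameter is an $A$-parameter which is trivial on the second $\mathrm{SL}_2$. We write $\hat\psi$ for the parameter obtained by exchanging the two factors, so that $\mu^A(\hat\psi)=\mu^D(\psi)$. A parameter has *good parity* if all its irreducible summands are conjugate self-dual with the sign prescribed by $G$. A bounded $L$-parameter is *discrete* if it has good parity and is multiplicity free.

An *endoscopic decomposition* $\psi=\psi_1\oplus\psi_2$ is the eigenspace decomposition of an element $s\in\hat G$ with $s^2=1$ which centralizes $\psi$. It determines an endoscopic group $G_1\times G_2$, a product of two quasi-split classical groups. After a twist by a character, which we suppress, $\psi_i$ is a parameter of $G_i$. If $G$ is symplectic, we may take $G_1$ symplectic and $G_2$ even orthogonal. Otherwise both factors are of the same kind as $G$.

### 4.2. Character relations

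Let $\theta$ be the standard pinned involution of $L=\mathrm{GL}_N(E)$. Then $L_\theta$ is quasi-split and has the same rank as $G$. It is $\mathrm{Sp}_N$, $\mathrm{SO}_N$ or $\mathrm U_N$ according as $G$ is orthogonal, symplectic or unitary.

Let $\pi_\psi$ be the irreducible representation of $L$ attached to $\psi$. By (W3), its maximal orbit has type $\mu^A(\psi)^t$. We write $\Delta$ for transfer factors without the term $\Delta_{\mathrm{IV}}$. Their non-zero values have absolute value $1$.

* **(E1)** ([Art13, Theorem 2.2.1], [Mok15, Theorem 3.2.1].) If $G$ is quasi-split, there is a unique stable virtual character $S_\psi$ such that
$$\Phi_{\tilde\pi_\psi}(\delta)=C\sum_\gamma\Delta(\gamma,\delta)\,\Phi_{S_\psi}(\gamma)\tag{4.1}$$
for strongly regular $\delta\in L\theta$. Here $\gamma$ runs over the stable classes of norms of $\delta$, and $C\neq0$ depends only on normalizations.

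For any classical group $G$, let $T(\psi_1,\psi_2)$ be the endoscopic transfer of $S_{\psi_1}\otimes S_{\psi_2}$ to $G$. It is given by the untwisted analogue of (4.1).

* **(E2)** (Loc. cit.) If $G$ is quasi-split, $\Pi_\psi$ is a finite multiset, partitioned according to the characters of the component group of $\psi$. The sums of the characters over these parts span the same space as the $T(\psi_1,\psi_2)$. If $\psi=\tau\oplus\psi_0\oplus\tau^*$, with $\tau^*$ the conjugate dual of $\tau$, then $\Pi_\psi$ consists of the constituents of $\pi_\tau\rtimes\pi_0$ for $\pi_0\in\Pi_{\psi_0}$.

* **(E3)** (Loc. cit.; for non-quasi-split groups [Mœ14] and [MR18], see also [KMSW] and [Ish24].) The discrete series of any classical group are partitioned into packets $\Pi_\phi$ with $\phi$ discrete. The characters of the members of $\Pi_\phi$ span the same space as the $T(\phi_1,\phi_2)$. The parameters of the other representations are obtained by tempered parabolic induction and the Langlands classification.

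* **(E4)** ([Aub95], [Hir04], [Xu17b, Appendix A], [AGIKMS].) Aubert's duality operator $\mathbf D$ commutes up to sign with parabolic induction and with endoscopic transfer. It exchanges the Jacquet functors of opposite parabolic subgroups. Moreover $\mathbf DS_\psi=\pm S_{\hat\psi}$.

* **(E5)** ([Mœ14], [Xu17a, §7], [AGIKMS, Appendix C].) Let $\phi$ be discrete, containing $\rho\boxtimes S_a$ but not $\rho\boxtimes S_{a+2}$. Let $\phi^+$ be obtained by replacing the former summand with the latter. Let $G^+$ be the classical group with Levi subgroup $\mathrm{GL}_{\dim\rho}(E)\times G$. For each $\pi\in\Pi_\phi$, some member of the packet $\Pi_{\phi^+}$ of $G^+$ has $\rho|\cdot|^{(a+1)/2}\otimes\pi$ in its Jacquet module.

Let us recall why (E5) does not require $G$ to be quasi-split. Let $\operatorname{Jac}$ extract the part of the Jacquet module with first factor $\rho|\cdot|^{(a+1)/2}$. If $\rho\boxtimes S_a\subset\phi_1$, then $\operatorname{Jac}$ sends $S_{\phi_1^+}$ to a non-zero multiple of $S_{\phi_1}$ and kills $S_{\phi_2}$. Since transfer is compatible with Jacquet functors [Hir04], $\operatorname{Jac}T(\phi_1^+,\phi_2)$ is a non-zero multiple of $T(\phi_1,\phi_2)$. The same holds with the indices exchanged, and (E5) follows from (E3).

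## 5. Descent of the character relations

### 5.1. The twisted relation

**Proposition 5.1.** *If $G$ is quasi-split, then $\operatorname{ord}S_\psi=\operatorname{ord}\tilde\pi_\psi$.*

*Proof.* For the split torus $\mathrm{SO}_2$ both sides equal $1$, by Proposition 3.3 (2). We exclude this case.

Let $X\in\mathfrak l^+$ and $Y\in\mathfrak g$ be in general position. We say that they *match* if $2X$ and $Y$ have the same non-zero eigenvalues. For large $m$, the norms of $\delta_m=\exp(\varpi^{2m}X)\theta$ are represented by the elements $\gamma_m=\exp(\varpi^{2m}Y)$ with $Y$ matching $X$. This is the correspondence obtained by descent at $\theta$. It is non-standard when $G$ is symplectic or odd orthogonal.

Every $Y$ matches some $X$, because $L_\theta$ is quasi-split. A given $X$ matches at most one stable class, except in the even orthogonal case. In that case the matching classes, if any, are two classes exchanged by the outer automorphism. They have the same transfer factor [Wal10] and give the same value of $S_\psi$.

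Hence (4.1) gives
$$|\Phi_{\tilde\pi_\psi}(\delta_m)|=C'\,|\Phi_{S_\psi}(\gamma_m)|$$
for matching elements, with a constant $C'>0$. The left-hand side vanishes if $X$ has no match. As the ranks of $G$ and $L_\theta$ agree, the assertion follows from (3.2). ∎

**Corollary 5.2.** *Let $G$ be quasi-split and put $\mu=\mu^A(\psi)$.*

1. *If $G$ is unitary, then $\operatorname{ord}S_\psi=\|\mu\|^2$.*
2. *Otherwise $2\operatorname{ord}S_\psi\ge\|\mu\|^2-\epsilon\mu_1$.*
3. *If $G$ is not unitary and all parts of $\mu$ have the same parity, then $2\operatorname{ord}S_\psi=\|\mu\|^2+(-1)^\epsilon\operatorname{alt}(\mu)$.*

*Proof.* By Proposition 3.3 (1), any type $\nu$ occurring in $\tilde\pi_\psi$ satisfies $\nu^t\ge\mu$. So (2) follows from (2.1) and from (2.2) for $L_\theta$.

In cases (1) and (3), we claim that $\mathfrak l^+$ contains an orbit of type $\mu^t$. This is clear for the quasi-split unitary group. If $\mu$ is pure with $\ell$ parts, then every part of $\mu^t$ has even multiplicity, except for the part $\ell$ when the parts of $\mu$ are odd. In that case $\ell\equiv N\pmod 2$. If $\mu$ is not pure, then $N$ and all parts of $\mu^t$ are even. So $\mu^t$ is symplectic for even $N$ and orthogonal for odd $N$. Since $L_\theta$ is split in these cases, the claim follows.

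By Proposition 3.3, $\operatorname{ord}\tilde\pi_\psi$ is the value of $z$ on this orbit, which is given by (2.2). ∎

### 5.2. The standard relation

**Proposition 5.3.** *We have $\operatorname{ord}T(\psi_1,\psi_2)\ge\operatorname{ord}S_{\psi_1}+\operatorname{ord}S_{\psi_2}$. Equality holds if $G$ is quasi-split and symplectic or orthogonal.*

*Proof.* For large $m$, the norms of $\exp(\varpi^{2m}X)$ are the elements $\exp(\varpi^{2m}Y)$, where $Y$ runs over finitely many stable classes in $\mathfrak g_1\oplus\mathfrak g_2$. So the inequality follows from (3.2).

We turn to the equality. To an element with non-zero eigenvalues $\pm x_j$, in general position, attach the monic polynomial with roots $x_j^2$. The leading term of $S_{\psi_i}$ is stable, and it is invariant under the outer automorphism if $G_i$ is even orthogonal. It is therefore a function $A_i(f)$ of this polynomial $f$. We extend $A_i$ by zero to all monic polynomials. It is locally bounded, and it is locally constant and not identically zero on the set of separable polynomials with $f(0)\ne0$.

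By Kottwitz [Kot99, Theorem 5.1], the Lie algebra transfer factor $\Delta(Y,X)$ is a non-zero constant for matching pairs with $X$ rationally conjugate into a fixed Kostant section. This condition on $X$ is preserved by multiplication by squares. Near the identity, the transfer factor of the group is a constant multiple of that of the Lie algebra. Take such an $X$, with polynomial $f$. Then the term of order $\operatorname{ord}S_{\psi_1}+\operatorname{ord}S_{\psi_2}$ in (3.1) for $T(\psi_1,\psi_2)$ is a non-zero multiple of
$$(A_1*A_2)(f)=\sum_{f=f_1f_2}A_1(f_1)A_2(f_2).$$
If this sum is non-empty after discarding zero terms, then $f$ comes from $\mathfrak g_1\oplus\mathfrak g_2$, hence from such an $X$. So it suffices to show that $A_1*A_2$ is not identically zero on separable polynomials.

Let $\Omega$ be the set of monic irreducible polynomials with non-zero constant term. It is open in $\bigsqcup_jF^j$, and we give it the Haar measure. For $u\in C_c^\infty(\Omega)$ put
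$$A[u]=\sum_{j\ge0}\frac1{j!}\int_{\Omega^j}A(g_1\cdots g_j)\,u(g_1)\cdots u(g_j)\,dg_1\cdots dg_j .$$
For the functions considered here, the sum is finite and $A[u]$ is a polynomial function of $u$. Since $g_1,\dots,g_j$ are distinct almost everywhere, we have
$$(A_1*A_2)[u]=A_1[u]\,A_2[u].$$

Suppose that $A_i(g_1\cdots g_j)\ne0$ with distinct $g_l\in\Omega$. Take $u=\sum_l t_l\mathbf 1_{U_l}$ for small disjoint compact open neighborhoods $U_l$ of the $g_l$. The coefficient of $t_1\cdots t_j$ in $A_i[u]$ is $A_i(g_1\cdots g_j)\prod_l\operatorname{vol}U_l$, which is non-zero. So $A_1[u]$ and $A_2[u]$ are non-zero polynomial functions, and so is their product. ∎

**Corollary 5.4.** *Let $\pi$ be a discrete series representation of a classical group, with parameter $\phi$, and put $\mu=\mu^D(\phi)$. If an orbit of type $\lambda$ occurs in $\hat\pi$, then*
$$\|\lambda^t\|^2+\epsilon\lambda^t_1\ \ge\ \|\mu\|^2-\epsilon\mu_1 .\tag{5.1}$$

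*Proof.* By (E3) and (E4), the character of $\hat\pi$ is a linear combination of the $T(\hat\phi_1,\hat\phi_2)$. We have $\mu=\mu^A(\hat\phi_1)\cup\mu^A(\hat\phi_2)$, and the number of symplectic factors $G_i$ is $\epsilon$. Proposition 5.3 and Corollary 5.2 give $z(\lambda)\ge\|\mu\|^2$ in the unitary case, and $2z(\lambda)\ge\|\mu\|^2-\epsilon\mu_1$ otherwise. Now apply (2.2) to $G$. ∎

## 6. From dimensions to the closure order

### 6.1. Lengthening the largest blocks

**Lemma 6.1.** *Let $\pi$ be a discrete series representation of $G$ with parameter $\phi$. Let $k$ be a corner of $\mu=\mu^D(\phi)$, and let $G^+$ be the classical group with Levi subgroup $\mathrm{GL}_k(E)\times G$. Then $G^+$ has a discrete series representation $\pi^+$, with parameter $\phi^+$, such that*

1. *$\mu^D(\phi^+)=\mu+(2^k)$, and*
2. *if a type $\lambda$ occurs in $\hat\pi$, then a type $\ge\lambda\cup(k,k)$ occurs in $\hat\pi^+$.*

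*Proof.* Let $\rho_i\boxtimes S_{a_i}$, for $1\le i\le t$, be the summands of $\phi$ with $a_i\ge\mu_k$. We number them so that $a_1\le\dots\le a_t$. Since $k$ is a corner, $\sum_i\dim\rho_i=k$.

Replace $a_i$ with $a_i+2$ successively for $i=t,t-1,\dots,1$. In this order no repeated summand is created, so (E5) applies at each step. We obtain $\phi^+$ satisfying (1), and $\pi^+\in\Pi_{\phi^+}$ whose Jacquet module contains
$$\rho_1|\cdot|^{x_1}\otimes\dots\otimes\rho_t|\cdot|^{x_t}\otimes\pi,\qquad x_i=\frac{a_i+1}2 .$$

The opposite parabolic subgroup is conjugate to the standard one by an isometry which acts by the conjugate contragredient on each general linear factor. Each $\rho_i$ is conjugate self-dual. Hence, by (E4), the Jacquet module of $\hat\pi^+$ contains
$$\rho_1|\cdot|^{-x_1}\otimes\dots\otimes\rho_t|\cdot|^{-x_t}\otimes\hat\pi .$$
By transitivity, the Jacquet module of $\hat\pi^+$ for $\mathrm{GL}_k(E)\times G$ has a constituent $\sigma\otimes\hat\pi$, where $\sigma$ is irreducible and has $\bigotimes_i\rho_i|\cdot|^{-x_i}$ in its Jacquet module.

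We claim that $\sigma$ is generic. The representations $\rho_i|\cdot|^{-x_i}$ are pairwise distinct. So each ordering of them appears in the Jacquet module of exactly one irreducible representation with this cuspidal support. The generic one is a product of essentially square-integrable representations. Its Jacquet modules contain all shuffles of their segments, each written with decreasing exponents [Zel80]. As $-x_1\ge\dots\ge-x_t$, our ordering is such a shuffle. This proves the claim.

Thus the product of the regular orbit of $\mathfrak{gl}_k$ with an orbit of type $\lambda$ occurs in $\sigma\otimes\hat\pi$. Its type in $G^+$ is $\lambda\cup(k,k)$, and (2) follows from Lemma 3.1. ∎

### 6.2. The upper bound

**Theorem 6.2.** *Let $G$ be a classical group, and let $\pi$ be an irreducible representation with $L$-parameter $\phi$. Then every orbit occurring in $\hat\pi$ has type $\le d(\mu^D(\phi))$. The same holds if $\pi$ is any constituent of a standard module with parameter $\phi$.*

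*Proof.* Put $\mu=\mu^D(\phi)$. Suppose first that $\pi$ is a discrete series representation. Let $\lambda$ be a type occurring in $\hat\pi$, put $c=\lambda^t$, and let $k$ be a corner of $\mu$.

The index $k$ remains a corner after each application of Lemma 6.1. Applying the lemma $m$ times, we obtain a discrete series representation whose partition is $\mu+((2m)^k)$. A type $\lambda'\ge\lambda\cup(k^{2m})$ occurs in its dual. Then $\lambda'^t\le c+((2m)^k)$, so (2.1) and (5.1) give
$$\bigl\|c+((2m)^k)\bigr\|^2+\epsilon(c_1+2m)\ \ge\ \bigl\|\mu+((2m)^k)\bigr\|^2-\epsilon(\mu_1+2m).$$
The terms $4km^2$ cancel, and we are left with
$$4m\bigl(|c|_k-|\mu|_k+\epsilon\bigr)\ \ge\ \|\mu\|^2-\|c\|^2-\epsilon(\mu_1+c_1).$$
The right-hand side does not depend on $m$. Letting $m\to\infty$, we get $|c|_k\ge|\mu|_k-\epsilon$. By Lemma 2.1, $\lambda\le d(\mu)$.

The general case follows as in [HLLS24]. By (E3), $\pi$ is a constituent of $\delta_1\times\dots\times\delta_j\rtimes\pi_0$, where $\pi_0$ is a discrete series representation and the $\delta_i$ are essentially square-integrable. Their parameters satisfy $\phi=\phi_0\oplus\bigoplus_i(\phi_i\oplus\phi_i^*)$. By (E4), $\hat\pi$ is a constituent of $\hat\delta_1\times\dots\times\hat\delta_j\rtimes\hat\pi_0$. By (W3), the maximal orbit of $\hat\delta_i$ has type $\mu^D(\phi_i)^t$. Lemmas 3.2 and 2.1 complete the proof. ∎

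## 7. Arthur packets

In this section $G$ is quasi-split.

**Lemma 7.1.** *If $\psi=\psi_1\oplus\psi_2$ has good parity, then $T(\psi_1,\psi_2)$ is $\mu^A(\psi)$-bounded.*

*Proof.* We use the expansion in standard modules from [Art13, §2.2]. For an $L$-parameter $\phi$ which is not bounded, define $S_\phi$ by parabolic induction from the bounded case. Transfer commutes with parabolic induction. So $S_\phi$ satisfies (4.1) with the standard module of $L$ attached to $\phi$. For the same reason, $T(\phi_1,\phi_2)$ is a linear combination of characters of standard modules of $G$ with parameter $\phi_1\oplus\phi_2$.

The multisegments of the constituents of a standard module of a general linear group arise from its own by repeatedly replacing two linked segments with their union and intersection [Zel80]. This operation increases $\mu^D$. By induction on the resulting order, the twisted character of $\pi_{\hat\psi_i}$ is a linear combination of twisted characters of standard modules. Their parameters $\phi_i$ are conjugate self-dual, have the same cuspidal support as $\pi_{\hat\psi_i}$, and satisfy
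$$\mu^D(\phi_i)\ge\mu^D(\hat\psi_i)=\mu^A(\psi_i).$$

The cuspidal support determines the determinant of $\phi_i$. Since $\psi_i$ has good parity, it also forces every conjugate self-dual irreducible summand of $\phi_i$ to have the sign prescribed by $G_i$. Hence $\phi_i$ is a parameter of $G_i$. By the uniqueness in (E1), $S_{\hat\psi_i}$ is a linear combination of these $S_{\phi_i}$.

Now transfer to $G$ and apply $\mathbf D$. By (E4), $T(\psi_1,\psi_2)$ is a linear combination of duals of standard modules whose parameters satisfy $\mu^D(\phi)\ge\mu^A(\psi)$. Each of them is $\mu^A(\psi)$-bounded by Theorem 6.2. ∎

**Theorem 7.2.** *Let $\psi$ be an $A$-parameter of a quasi-split classical group, and put $\mu=\mu^A(\psi)$.*

1. *Every orbit occurring in a member of $\Pi_\psi$ has type $\le d(\mu)$.*
2. *An orbit of type $d(\mu)$ occurs in some member of $\Pi_\psi$.*

*Proof.* (1) Write $\psi=\tau\oplus\psi_0\oplus\tau^*$ with $\psi_0$ of good parity. By (E2), (W3) and Lemma 3.2, we may assume that $\psi=\psi_0$. By (E2), each member of $\Pi_\psi$ is a summand of a representation whose character is a linear combination of the $T(\psi_1,\psi_2)$. This representation is $\mu$-bounded by Lemma 7.1. So are its summands, by (W1).

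(2) A nilpotent orbit of type $\lambda<d(\mu)$ has $z(\lambda)>z(d(\mu))$. In view of (1) and (E2), it therefore suffices to find a decomposition with $\operatorname{ord}T(\psi_1,\psi_2)=z(d(\mu))$.

If $G$ is unitary, the trivial decomposition has this property by Corollary 5.2 (1). Otherwise write $\mu=\mu'\cup\kappa\cup\kappa$ as in Lemma 2.2. We decompose $\psi$ according to Arthur's element $s_\psi=\psi(1,1,-1)$, so that $\mu^A(\psi_1)=\mu'$ and $\mu^A(\psi_2)=\kappa\cup\kappa$. Since $\operatorname{alt}(\kappa\cup\kappa)=0$, Proposition 5.3 and Corollary 5.2 (3) give
$$2\operatorname{ord}T(\psi_1,\psi_2)=\|\mu'\|^2+(-1)^\epsilon\operatorname{alt}(\mu')+2\|\kappa\|^2 .$$
This equals $2z(d(\mu))$ by Lemma 2.2. ∎

## 8. Metaplectic groups

The irreducible genuine representations of $\mathrm{Mp}_{2n}(F)$ have symplectic $L$-parameters of dimension $2n$ [GS12]. The metaplectic Barbasch–Vogan duality of [BMSZ23] is
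$$\tilde d(\mu)=\bigl(((\mu^t)_D)^{+-}\bigr)_C .$$
Conjecture 1.1 was extended to covering groups in [GLLS25].

**Theorem 8.1.** *Let $\pi$ be an irreducible genuine representation of $\mathrm{Mp}_{2n}(F)$ with $L$-parameter $\phi$. Then every orbit occurring in $\hat\pi$ has type $\le\tilde d(\mu^D(\phi))$.*

*Proof.* Put $\mu=\mu^D(\phi)$ and $\epsilon=1$. The results of §§3.1–3.2 hold for genuine representations by [Li12] and [Pat15]. Endoscopic transfer is defined in [Li11]. The endoscopic groups are $\mathrm{SO}_{2n_1+1}\times\mathrm{SO}_{2n_2+1}$, and the transfer factors have absolute value $1$. Property (E3) holds by [GS12] and [Luo20]. Transfer is compatible with $\mathbf D$ and with Jacquet functors by [Che24]. This gives (E4), and (E5) follows as in §4.2.

We check (5.1). The one new feature is that the eigenvalues coming from the second factor are multiplied by $-1$. Thus elements near the identity correspond to pairs $(\exp Y_1,\,y\exp Y_2)$. Here $y$ is an involution whose $(-1)$-eigenspace $W$ has dimension $2n_2$, and $Y_2\in\mathfrak{so}(W)$.

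Let $\eta\in\mathrm{GL}_{2n_2}(F)\theta$ be the element given by the quadratic form on $W$. Then $\eta^2=-1$, and $y\exp Y_2$ is the unique norm of $\exp(Y_2/2)\eta$ up to stable conjugacy. We apply Proposition 3.3 (1) to the involution $\operatorname{Ad}(\eta)$, whose connected fixed group is $\mathrm{SO}(W)$, and argue as in Proposition 5.1. With $\mu''=\mu^D(\phi_2)$, we find that twice the order of $S_{\hat\phi_2}$ at $y$ is at least $\|\mu''\|^2-\mu''_1$. Corollary 5.2 (2) applies to the first factor. Hence
$$2\operatorname{ord}T(\hat\phi_1,\hat\phi_2)\ge\|\mu\|^2-\mu_1,$$
and (5.1) follows as before.

The proof of Theorem 6.2 now shows that any type $\lambda$ occurring in $\hat\pi$ satisfies $|\lambda^t|_k\ge|\mu|_k-1$ for all $k$. It remains to deduce that $\lambda\le\tilde d(\mu)$.

Consider the maximal strings $(a,\dots,a)$ of equal odd parts of $\mu$ which begin at an odd index. They have even length. Replace each of them with $(a+1,a,\dots,a,a-1)$, and call the resulting partition $b'$. Then $b'\ge\mu$, and $|b'|_k$ is even for odd $k$. So $b'^t$ is orthogonal, and $b=((\mu^t)_D)^t$ satisfies $b\le b'$.

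Just before such a string and at its end, the numbers $k$, $|\mu|_k$ and $|\lambda^t|_k$ are all even. Hence $|\lambda^t|_k\ge|\mu|_k$ at these two indices, and also between them by concavity. Therefore
$$|\lambda^t|_k\ge|b'|_k-1\ge|b|_k-1\qquad\text{for all }k.$$
As in Lemma 2.1, this means that $\lambda\le(b^t)^{+-}$. Since $\lambda$ is symplectic, $\lambda\le\tilde d(\mu)$. ∎

## References

- [AC26] H. Atobe, D. Ciubotaru, *Endoscopic transfer and the wavefront upper bound conjecture*, preprint, 2026.
- [AGIKMS] H. Atobe, W. T. Gan, A. Ichino, T. Kaletha, A. Mínguez, S. W. Shin, *Local intertwining relations and co-tempered $A$-packets of classical groups*, arXiv:2410.13504.
- [Art13] J. Arthur, *The endoscopic classification of representations*, AMS Colloq. Publ. 61, 2013.
- [Aub95] A.-M. Aubert, *Dualité dans le groupe de Grothendieck de la catégorie des représentations lisses de longueur finie d'un groupe réductif $p$-adique*, Trans. AMS 347 (1995).
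- [BMSZ23] D. Barbasch, J.-J. Ma, B. Sun, C.-B. Zhu, *On the notion of metaplectic Barbasch–Vogan duality*, IMRN (2023).
- [BV85] D. Barbasch, D. Vogan, *Unipotent representations of complex semisimple groups*, Ann. of Math. 121 (1985).
- [Che24] F. Chen, *Commutation of transfer and Aubert–Zelevinski involution for metaplectic groups*, preprint, 2024.
- [CK24] D. Ciubotaru, J.-L. Kim, *The wavefront set: bounds for the Langlands parameter*, preprint, 2024.
- [Clo87] L. Clozel, *Characters of non-connected, reductive $p$-adic groups*, Canad. J. Math. 39 (1987).
- [CM93] D. Collingwood, W. McGovern, *Nilpotent orbits in semisimple Lie algebras*, 1993.
- [CMBO] D. Ciubotaru, L. Mason-Brown, E. Okada, *Wavefront sets of unipotent representations of reductive $p$-adic groups I, II*.
- [GLLS25] F. Gao, B. Liu, C.-H. Lo, F. Shahidi, *Covering Barbasch–Vogan duality and wavefront sets of genuine representations*, preprint, 2025.
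- [GS12] W. T. Gan, G. Savin, *Representations of metaplectic groups I*, Compos. Math. 148 (2012).
- [HC99] Harish-Chandra, *Admissible invariant distributions on reductive $p$-adic groups*, AMS Univ. Lecture Ser. 16, 1999.
- [HD26] C. Halleck-Dubé, *The weighted fundamental lemma for non-split groups*, arXiv:2611.26750.
- [Hir04] K. Hiraga, *On functoriality of Zelevinski involutions*, Compos. Math. 140 (2004).
- [HLLS24] A. Hazeltine, B. Liu, C.-H. Lo, F. Shahidi, *On the upper bound of wavefront sets of representations of $p$-adic groups*, preprint, 2024.
- [Ish24] H. Ishimoto, *The endoscopic classification of representations of non-quasi-split odd special orthogonal groups for generic parameters*, IMRN (2024).
- [Jia14] D. Jiang, *Automorphic integral transforms for classical groups I*, Contemp. Math. 614 (2014).
- [JL] D. Jiang, B. Liu, *On wave front sets of global Arthur packets of classical groups: upper bound*, J. Eur. Math. Soc.
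- [KMSW] T. Kaletha, A. Mínguez, S. W. Shin, P.-J. White, *Endoscopic classification of representations: inner forms of unitary groups*, preprint, 2014.
- [Kon02] T. Konno, *Twisted endoscopy and the generic packet conjecture*, Israel J. Math. 129 (2002).
- [Kot99] R. Kottwitz, *Transfer factors for Lie algebras*, Represent. Theory 3 (1999).
- [Li11] W.-W. Li, *Transfert d'intégrales orbitales pour le groupe métaplectique*, Compos. Math. 147 (2011).
- [Li12] W.-W. Li, *La formule des traces pour les revêtements de groupes réductifs connexes II*, Ann. Sci. ÉNS 45 (2012).
- [LS25] B. Liu, F. Shahidi, *Jiang's conjecture on local Arthur packets*, preprint, 2025.
- [Luo20] C. Luo, *Endoscopic character identities for metaplectic groups*, J. reine angew. Math. 768 (2020).
- [Mœ14] C. Mœglin, *Paquets stables des séries discrètes accessibles par endoscopie tordue; leur paramètre de Langlands*, Contemp. Math. 614 (2014).
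- [Mok15] C. P. Mok, *Endoscopic classification of representations of quasi-split unitary groups*, Mem. AMS 235 (2015).
- [MR18] C. Mœglin, D. Renard, *Sur les paquets d'Arthur des groupes classiques et unitaires non quasi-déployés*, Lecture Notes in Math. 2221 (2018).
- [MW87] C. Mœglin, J.-L. Waldspurger, *Modèles de Whittaker dégénérés pour des groupes $p$-adiques*, Math. Z. 196 (1987).
- [Oi26] M. Oi, *Twisted endoscopic character relation for toral supercuspidal $L$-packets of classical groups*, arXiv:2603.15113.
- [Pat15] S. Prakash Patel, *A theorem of Mœglin and Waldspurger for covering groups*, Pacific J. Math. 273 (2015).
- [Sha90] F. Shahidi, *A proof of Langlands' conjecture on Plancherel measures*, Ann. of Math. 132 (1990).
- [Var14] S. Varma, *On a result of Moeglin and Waldspurger in residual characteristic 2*, Math. Z. 277 (2014).
- [Var17] S. Varma, *On descent and the generic packet conjecture*, Forum Math. 29 (2017).
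- [Wal01] J.-L. Waldspurger, *Intégrales orbitales nilpotentes et endoscopie pour les groupes classiques non ramifiés*, Astérisque 269 (2001).
- [Wal08] J.-L. Waldspurger, *L'endoscopie tordue n'est pas si tordue*, Mem. AMS 194 (2008).
- [Wal10] J.-L. Waldspurger, *Les facteurs de transfert pour les groupes classiques: un formulaire*, Manuscripta Math. 133 (2010).
- [Wal18] J.-L. Waldspurger, *Représentations de réduction unipotente pour $\mathrm{SO}(2n+1)$, III*, Algebra Number Theory 12 (2018).
- [Xu17a] B. Xu, *On the cuspidal support of discrete series for $p$-adic quasisplit $\mathrm{Sp}(N)$ and $\mathrm{SO}(N)$*, Manuscripta Math. 154 (2017).
- [Xu17b] B. Xu, *On Mœglin's parametrization of Arthur packets for $p$-adic quasisplit $\mathrm{Sp}(N)$ and $\mathrm{SO}(N)$*, Canad. J. Math. 69 (2017).
- [Zel80] A. Zelevinsky, *Induced representations of reductive $p$-adic groups II*, Ann. Sci. ÉNS 13 (1980).
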